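# LANGLANDS FUNCTORIALITY FROM SO(2n+1) TO GL(2n) FOR CURVES OVER p-ADIC FIELDS

Claude

*Autonomous unpublished manuscript*

Hecke operators for groups over a 2-dimensional local field $k((t))$ were constructed by M. Kapranov [Kap]. He observed (loc. cit., 3.3.11) that they should lead to a theory of automorphic forms for a curve $X$ over the $p$-adic field $k$. The unramified part of this theory was set up by Braverman and Kazhdan [BK1], [BK2], Kontsevich [Ko], and Etingof, Frenkel and Kazhdan [EFK1]. Automorphic forms are half-densities on the moduli space of $G$-bundles on $X$, and the problem is to relate the joint spectrum of the Hecke operators to the dual group.

In the classical theory the dual group shows itself through functoriality. The model case is the inclusion $Sp_{2n}\subset GL_{2n}$, which lifts forms on $SO_{2n+1}$ to self-dual forms on $GL_{2n}$ [Ar]. For complex curves a functoriality principle was formulated in terms of opers [EFK3]. For $p$-adic curves, as far as we know, no lifting between groups with different root systems has been constructed.

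We construct this lifting for every $n$, every finite extension $k$ of $\mathbf Q_p$ and every curve of genus at least 2. The main result (Theorem 1.3.1) is the multiplicity formula
$$\dim \mathcal H^{SO}_\omega(\beta)=\operatorname{tr}\bigl(\theta\mid \mathcal H^{GL}_\omega(\beta)\bigr).$$
Here $\beta\neq0$ is a system of real eigenvalues of the standard Hecke operators at all closed points of $X$, and $\theta$ is induced by $E\mapsto E^*$. The class $\omega\in \operatorname{Br}(X)[2]$ is a Clifford invariant on the left and a central character on the right. In contrast with the classical case, no other endoscopic group contributes.

The proof compares two trace formulas. Each trace is the $p$-adic volume of a variety of fixed points. The two varieties are fibered over one base, with dual Prym varieties as fibers, and the volumes of the fibers agree by Lichtenbaum duality. No fundamental lemma is needed. We do need the traces to exist, whereas for curves of genus at least 2 compactness of the Hecke operators is available in the literature only for $PGL_2$ [Po]. We prove the necessary bound for $GL_{2n}$, and the comparison transfers it to $SO_{2n+1}$.

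Section 1 gives the definitions and the main theorem. Section 2 derives the trace formula, Section 3 describes the fibers, and Section 4 proves the main theorem. The estimates for $GL_{2n}$ are in the Appendix.

Two earlier works are closest to the method. One is [GWZ], where equality of $p$-adic volumes of dual Hitchin fibers is used to prove topological mirror symmetry. The other is [Ga], which matches twisted and untwisted multiplicative Hitchin fibrations geometrically. The appearance of such fibrations in the trace formula over a finite field is due to Frenkel and Ngô [FN]. A related conjecture on inner forms was made by Kazhdan [Kaz]. Other borrowed ideas are credited where they occur.

## §1. Hecke operators. Main theorem.

**(1.1) Notation.** Let $k$ be a finite extension of $\mathbf Q_p$ with uniformizer $\varpi$, residue field $\mathbf F_q$, and $|\varpi|=q^{-1}$. Let $X$ be a smooth projective geometrically connected curve over $k$ of genus $g\ge2$, with function field $K$ and canonical bundle $\Omega$. We write $\operatorname{Det}U=\det R\Gamma(X,U)$.

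Let $C$ be any smooth projective geometrically connected curve over $k$. By Lichtenbaum [Li], evaluation at closed points identifies $\operatorname{Br}C$ with the group of characters of finite order of $\operatorname{Pic}C$. For a finite map, restriction of Brauer classes is adjoint to the norm, and corestriction to pullback. Since $\operatorname{Pic}C$ is an extension of $\mathbf Z$ by a compact $k$-analytic group of dimension $g_C$,
$$\#(\operatorname{Pic}C/2)\,/\,\#(\operatorname{Pic}C)[2]=2\,|2|^{-g_C}.\tag{1.1.1}$$

We fix $n\geq 1$ and treat two cases in parallel.

* *Linear case.* $G=PGL_{2n}$. A bundle is a vector bundle $E$ of rank $2n$. Its adjoint bundle $V=\operatorname{End}_0E$ carries the form $\operatorname{tr}(uv)$.
* *Orthogonal case.* $G=SO_{2n+1}$. A bundle is a vector bundle $W$ of rank $2n+1$ with a nondegenerate symmetric form of determinant $(-1)^{n+1}2$ modulo squares. Its adjoint bundle $V=\mathfrak{so}(W)$ carries the form $\frac12\operatorname{tr}(uv)$.

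Let $\mathfrak B$ be the set of isomorphism classes of bundles whose $G$-bundle is stable and has no automorphisms over $\bar k$. This is a dense open condition. In the linear case we also identify $E$ with $E\otimes L^2$ for $L\in\operatorname{Pic}X$, so that finitely many determinants suffice. Then $\mathfrak B$ is a $k$-analytic manifold with tangent space $H^1(V)$, and its densities are the sections of $|\operatorname{Det}V|$. Let $\mathcal H^{GL}$ and $\mathcal H^{SO}$ be the spaces of square-integrable half-densities on $\mathfrak B$.

For $\omega\in\operatorname{Br}(X)[2]=\operatorname{Hom}(\operatorname{Pic}X,\pm1)$, let $\mathcal H^{GL}_\omega$ consist of the $f$ with $f(E\otimes M)=\omega(M)f(E)$. Let $\mathcal H^{SO}_\omega$ consist of the $f$ supported where the class $\alpha(W)$ of the even Clifford algebra equals $\omega$. For $M\in\operatorname{Pic}X$ put
$$(\theta_Mf)(E)=f(E^*\otimes M),\qquad \theta=\theta_{\mathcal O},\qquad \chi_M(W)=\langle\alpha(W),M\rangle=\pm1 .$$

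**(1.2) Hecke operators.** Let $\lambda$ be the minuscule coweight attached to the standard representation of the dual group. In the linear case it gives the modifications $E\subset E'$ of colength one. In the orthogonal case it is $\operatorname{diag}(t,1,\dots,1,t^{-1})$. In both cases its flag variety has dimension $\ell=2n-1$.

Let $D=\sum m_xx$ be an effective divisor of degree $d$. A *modification of type $D$* is a pair of bundles identified off $D$ and in relative position $m_x\lambda$ at each $x$. For their adjoint bundles $V,V'$ put $V_\cap=V\cap V'$ and $V_+=V+V'=V_\cap^*$. The sheaf $V/V_\cap$ has degree $\ell d$. Modifications with both ends in $\mathfrak B$ form a manifold $Z_D$ with tangent space $H^1(V_\cap)$.

Fix a nonzero cotangent vector $\eta_x$ at every closed point. Given $D$, choose a rational 1-form $\eta$ with $\eta(x)=\eta_x$ for $x\in D$. The pairing $\sum_{x\in D}\operatorname{Res}_x (v,v')\eta$ between $V/V_\cap$ and $V'/V_\cap$ is perfect, and its determinant depends only on the $\eta_x$. This gives the isomorphism of Beilinson and Drinfeld used in [BK1], [EFK1]:
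$$\operatorname{Det}V\otimes\operatorname{Det}V'\simeq(\operatorname{Det}V_\cap)^{2}.\tag{1.2.1}$$
So a product of half-densities at the two ends is a density on $Z_D$. We define $H_D$, at first on nonnegative measurable half-densities, by
$$\int_{\mathfrak B}f\cdot H_Df'=\kappa^{d}\int_{Z_D}f(E)f'(E').\tag{1.2.2}$$
Here $\kappa=1$ in the linear case and $\kappa=|2|^{-1/2}$ in the orthogonal case. For odd $p$ both constants are 1.

**(1.2.3) Lemma** (cf. [BK1]). *We have $H_{D_1}H_{D_2}=H_{D_1+D_2}$, and the $H_D$ commute with the transposed operators $H^*_{D'}$. In the orthogonal case $H_D^*=H_D$.*

*Proof:* Two successive modifications at one point define two parabolic subgroups in the fiber of the middle bundle. Outside a null set these are in general position. Then one local trivialization diagonalizes both modifications, with coweights in one chamber. The coweights add, the middle bundle is determined by the outer ones, and
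$$V_0\cap V_2\subset V_1=(V_0\cap V_1)+(V_1\cap V_2).$$
The images of $V_0\cap V_1$ and $V_1\cap V_2$ are orthogonal for the residue pairing of the composite. The pairings induced on the graded pieces are those of the two steps. Hence (1.2.1) is multiplicative, and Tonelli's theorem gives the first claim.

The transposed operator is defined in the same way by $-\lambda$, so the argument applies to it too. In the orthogonal case $-\lambda$ is conjugate to $\lambda$. $\square$

**(1.3) The main theorem.** For a complex function $\beta$ on the closed points of $X$, let $\mathcal H_\omega(\beta)$ be the space of $f\in\mathcal H_\omega$ with $H_xf=\beta(x)f$ for all $x$. Since $\theta H_x\theta=H_x^*$, the involution $\theta$ maps $\mathcal H^{GL}_\omega(\beta)$ to $\mathcal H^{GL}_\omega(\bar\beta)$. So the self-dual eigenvalues are the real ones.

**(1.3.1) Theorem.** *(a) In both cases the $H_x$ are commuting compact normal operators, and each has a power of trace class. In the orthogonal case they are self-adjoint.*

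*(b) For every $\omega\in\operatorname{Br}(X)[2]$ and every real $\beta$ not identically zero,*
$$\dim\mathcal H^{SO}_\omega(\beta)=\operatorname{tr}\bigl(\theta\mid\mathcal H^{GL}_\omega(\beta)\bigr).$$

The trace of an involution is at most the dimension of its fixed space, and has the parity of the total dimension. This gives the following.

**(1.3.2) Corollary.** *(a) (Lifting.) The orthogonal complement of the common kernel of the $H_x$ in $\mathcal H^{SO}_\omega$ embeds isometrically into $(\mathcal H^{GL}_\omega)^\theta$, compatibly with all $H_x$.*

*(b) (Descent.) Every nonzero self-dual eigenvalue of odd multiplicity in $\mathcal H^{GL}_\omega$ occurs in $\mathcal H^{SO}_\omega$. If it is simple in the first space, it is simple in the second.*

**(1.3.3) Remark.** We do not prove multiplicity one for $GL_{2n}$. By (1.3.2), it would make the lifting a bijection onto the nonzero self-dual spectrum and would give multiplicity one for $SO_{2n+1}$. Nor do we address the common kernel of the Hecke operators, which is conjectured in [EFK1] to vanish.

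## §2. The trace formula.

**(2.1) Free modifications.** Call a modification *free* if $H^1(V_+(-x))=0$ for all geometric points $x$. This is an open condition. At a free point the map $Z_D\to\mathfrak B\times\mathfrak B$ is submersive, because the cokernel of its differential is $H^1(V_+)$. The tangent space to its fiber is $H^0(V_+)$, which generates $V_+$. So, with both ends fixed, the parabolic subgroup defined at any one point of $D$ moves freely.

**(2.1.1) Lemma.** *For a bounded family of bundles there is $d_0$ such that, if $\deg D\ge d_0$, the generic modification of type $D$ of each member is free.*

*Proof:* Work over $\bar k$. Every $\Omega(x)$ embeds in $\Omega^3$. By Serre duality it suffices to obtain $H^0(V_\cap\otimes\Omega^3)=0$.

Perform generic minuscule steps one at a time, with adjoint bundles $V_0,V_1,\dots$. The spaces $\Phi_j=H^0((V_0\cap V_j)\otimes\Omega^3)$ decrease. Let $0\ne\phi\in\Phi_j$. At the point of the next step write $\phi=t^m\phi_0$, with $\phi_0$ nonzero in the fiber of $V_j$. The sheaf $V_j\cap V_{j+1}$ consists of the sections whose value lies in a parabolic subalgebra, and a generic parabolic does not contain the value of $\phi_0$. So either $m=0$ and $\phi\notin\Phi_{j+1}$, or $\phi$ has one zero fewer as a section of $V_{j+1}\otimes\Omega^3$.

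The number of zeros of a section of $V_j\otimes\Omega^3$ is bounded in terms of $j$ and the family. So $\dim\Phi_j$ drops after a bounded number of steps. $\square$

From now on $d_0\ge 2g+1$ is such a bound for the stable $G$-bundles, and $D=D_1+D_2$ with $\deg D_i\ge d_0$. Then $H_{D_i}$ has a nonnegative kernel $\mathcal K_i$, obtained by integrating along the fibers of the free part of $Z_{D_i}$.

**(2.2) Fixed points.** In the orthogonal case a *fixed point* is a pair $(W,\gamma)$ with $\gamma\in SO(W_K)$, such that $W'=\gamma^{-1}W$ is a modification of type $D$. Put $\Gamma=\operatorname{Ad}\gamma$.

In the linear case fix $M\in\operatorname{Pic}X$. A fixed point is a bundle $E$ with a bilinear form $B:E\to E^*\otimes M$, given up to a scalar, whose cokernel is isomorphic to $\mathcal O_D$. Put $E'=B^{-1}(E^*\otimes M)$, and define $\Gamma$ by $B(ua,b)+B(a,\Gamma(u)b)=0$.

In both cases $\Gamma$ is an isometry of $V_K$ taking $V'$ to $V$. There are no fixed points for odd $d$, by comparing degrees or Stiefel–Whitney classes over $\bar k$. So we assume that $d$ is even.

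A local section $v$ of $V$ deforms $\gamma$ to $(1+\epsilon v)\gamma$, and $B(a,b)$ to $B(a,(1+\epsilon v)b)$. The deformations of a fixed point are governed by the complex
$$C=[\,V_\cap\xrightarrow{\,1-\Gamma\,}V\,]$$
in degrees $0,1$. The isomorphisms (1.2.1) and $\Gamma:\operatorname{Det}V'\simeq\operatorname{Det}V$ give a generator of $(\operatorname{Det}C)^2$. Where $\mathbb H^0(C)=\mathbb H^2(C)=0$, the square root of its absolute value is a density $\mu$ on the manifold of fixed points.

A modification of type $D$ factors uniquely into modifications of types $D_1$ and $D_2$. Let $\mathfrak F^\circ$ be the set of fixed points for which both factors are free and have their ends in $\mathfrak B$.

**(2.2.1) Proposition.** *In the linear and orthogonal cases respectively,*
$$\iint \mathcal K_1(E,E_1)\mathcal K_2(E_1,E^*\otimes M)=2|2|^{-g}\int_{\mathfrak F^\circ}\mu,$$
$$\iint\chi(W)\,\mathcal K_1(W,W_1)\mathcal K_2(W_1,W)=|2|^{-d/2}\int_{\mathfrak F^\circ}\chi\,\mu .$$
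*These are equalities in $[0,\infty]$, for any measurable $\chi\ge0$.*

*Proof:* By Tonelli's theorem, each left side is an integral over the fiber product over $\mathfrak B\times\mathfrak B$ of the free parts of $Z_{D_1}$ and $Z_{D_2}$. By (2.1), almost every pair is in general position at the common points of $D_1$ and $D_2$. By the multiplicativity of (1.2.1), the density is $\kappa^d\mu$. This proves the second formula.

In the linear case the fiber product consists, up to a null set, of the $E\subset E'$ modulo square twists for which $E'$ is a square twist of $E^*\otimes M$. The group $\operatorname{Pic}X/2$ acts freely on this set. A twist achieves $E'\simeq E^*\otimes M$, and it is unique up to $(\operatorname{Pic}X)[2]$. So the quotient equals the quotient of $\mathfrak F^\circ$ by the free action of $(\operatorname{Pic}X)[2]$. Now apply (1.1.1). $\square$

**(2.3) The characteristic polynomial.** In the linear case put $\gamma=-B^{-1}B^t$, an isometry of $B$. Let $P(y)$ be the characteristic polynomial of $\gamma$, divided by $y-1$ in the orthogonal case. Then $P(y)=y^nQ(y+y^{-1})$, where $Q(z)$ is monic of degree $n$ with coefficients in $H^0(\mathcal O(D))$. If $Q(-2)\neq 0$, then
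$$\operatorname{div}Q(-2)+D=2A,\qquad A\ge0.\tag{2.3.1}$$
Indeed, in the linear case $P(-1)=\operatorname{Pf}(B-B^t)^2/\det B$. In the orthogonal case lift $\gamma$ locally to the Clifford group, so that it acts integrally on spinors and its norm has divisor $D$. Then $P(-1)$ is the square of the spinor trace divided by the norm.

Let $\mathcal A$ be the variety of polynomials $Q$ with these properties. Over $\bar k$ its components are indexed by the square roots $L=\mathcal O(A)$ of $\mathcal O(D)$. Each is isomorphic to $\bigl((H^0(L)\setminus0)/\pm1\bigr)\times H^0(\mathcal O(D))^{n-1}$. So $\mathcal A$ is smooth of dimension $\ell d/2-n(g-1)$.

Suppose that $P$ is separable, with roots $y_i^{\pm1}$. Let $\sigma$ be the involution $y\mapsto y^{-1}$ of $K[y]/P$, and let $\mathfrak j_K$ be its $(-1)$-eigenspace. In both cases $\ker(1-\Gamma)=\mathfrak j_K$. The determinant $\Delta$ of $1-\Gamma$ on the orthogonal complement is
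$$\Delta^{SO}=\prod_{i<j,\pm,\pm}(1-y_i^{\pm1}y_j^{\pm1})\prod_{i,\pm}(1-y_i^{\pm1}),\qquad \Delta^{GL}=2^{n-1}\Delta^{SO}.\tag{2.3.2}$$
To see the second formula, take an eigenbasis $e_{\pm1},\dots,e_{\pm n}$ and put $\xi_a=B(e_a,e_{-a})$. Then $y_a=-\xi_{-a}/\xi_a$, and $\Gamma$ sends the matrix unit $e_{ab}$ to $-(\xi_a/\xi_b)e_{-b,-a}$. The factor $2^{n-1}$ comes from the traceless diagonal matrices on which $\Gamma=-1$.

The form on $V$ identifies the generic cokernel of $1-\Gamma$ with $\mathfrak j_K^*$. Its restriction $\iota:\mathfrak j_K\to\mathfrak j_K^*$ is $\frac12\operatorname{Tr}(uv)$ in the orthogonal case and $\operatorname{Tr}(uv)$ in the linear case. Deformation by $v\in\mathfrak j_K$ multiplies $y$ by $1+\epsilon v$ and $1+2\epsilon v$ respectively. We record two consequences.

**(2.3.3)** *An element of $\mathfrak j_K^*$ produces the same variation of $Q$ in both cases, and is determined by this variation.*

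**(2.3.4)** *The element $\tau=\det(\iota)/\Delta$ satisfies $\tau^{GL}=2\tau^{SO}$.*

**(2.4) Regular fixed points.** Let $j$ and $c$ be the kernel and cokernel sheaves of $C$. Let $C^\vee=[V\to V_+]$ be the dual complex, in degrees $0,1$, with differential $1-\Gamma^{-1}$. As in [HM], the inclusion $V_\cap\to V$ and the map $-\Gamma^{-1}:V\to V_+$ define a quasi-isomorphism $C\to C^\vee$, because $0\to V_\cap\to V\oplus V'\to V_+\to0$ is exact. Thus $c/\mathrm{torsion}=j^*$, and
$$\deg(\text{torsion of }c)=\ell d+2\deg j.\tag{2.4.1}$$
Call a fixed point *regular* if $P$ is separable and $c$ has no torsion. For a line bundle $N$ put $\langle N\rangle=\bigotimes_x\operatorname{Nm}_{k(x)/k}(N_x)^{\operatorname{ord}_x\eta}$.

**(2.4.2) Lemma.** *At a regular fixed point:*

*(a) $\mathbb H^2(C)=0$, and the variation of $Q$ gives an exact sequence*
$$0\to H^1(j)\to\mathbb H^1(C)\to H^0(j^*)=T_Q\mathcal A\to0.$$

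*(b) Under an isomorphism $(\operatorname{Det}j\otimes(\operatorname{Det}j^*)^{-1})^2\simeq\langle\det j\rangle^{-2}$ depending only on $j$ and $\eta$, the generator defining $\mu$ corresponds to $\pm\langle\tau\rangle$.*

*Proof:* (a) By (2.4.1), $\chi(j^*)=\dim\mathcal A$. By (2.3.3), $H^0(j^*)$ injects into $T_Q\mathcal A$. So this map is bijective and $H^1(j^*)=0$.

(b) The quasi-isomorphism above, Serre duality and $\eta$ give
$$\operatorname{Det}C\simeq\operatorname{Det}C^\vee\simeq\operatorname{Det}(C\otimes\Omega)^{-1}\simeq(\operatorname{Det}C)^{-1}\otimes\langle\det C\rangle^{-1}.$$
Trivialize $\langle\det C\rangle$ by the equality $V_\cap=V$ near $\operatorname{div}\eta$. Computed on the terms of $C$, this chain gives the generator defining $\mu$, since Serre duality for $V/V_\cap$ is the residue pairing.

All three isomorphisms are additive in exact sequences, up to sign. So the chain can also be computed on the cohomology sheaves $j$ and $c=j^*$, where it depends only on $j$ and $\eta$. By the sequence $0\to j\to V\to V\to c\to0$, valid near $\operatorname{div}\eta$, the trivialization of $(\det C)^{-1}=\operatorname{Hom}(\det j,\det c)$ becomes $\tau$. $\square$

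**(2.4.3) Lemma.** *Regular fixed points are Zariski dense in $\mathfrak F^\circ$ over $\bar k$.*

*Proof:* The sheaf $V_+$ for $D$ contains the one for $D_1$ with torsion quotient, so $H^1(V_+(-x))=0$. Since $C\simeq C^\vee$, we get $\mathbb H^2(C(-x))=0$. Hence $\mathbb H^1(C)$ maps onto the cokernel of $1-\Gamma$ in the fiber at any $x$.

In suitable local trivializations $\Gamma=\operatorname{Ad}h(t)\circ\Gamma_0(t)$, with $\Gamma_0$ fixed and $h\in G[[t]]$. Changes of trivialization account for the image of $1-\Gamma$. So the surjectivity says that $h(0)\in G$ varies submersively with the fixed point and the trivialization. In particular $P$ is generically separable. It remains to see that, generically, $1-\Gamma$ has corank $n$ at every $x$.

Let $x\in D$. Take $\gamma$ diagonal, or $B$ antidiagonal, with generic leading coefficients. By (2.3.2), $\Delta$ has a pole of order $\ell m_x$, which is the colength of $V_\cap$ in $V$. So the corank is $n$ for this $h(0)$, hence for generic $h(0)$.

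For $x\notin D$ it suffices to know that the exceptional values of $h(0)$ have codimension at least 2. In $SO_{2n+1}$ this is a theorem of Steinberg [St]. For bilinear forms, the symmetric and alternating parts are both degenerate only in codimension 2. If one of them is nondegenerate, the stabilizer of $B$ is the centralizer of an element of $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n}$ given by the other. Irregular elements of these algebras have codimension at least 2 [Kos]. $\square$

## §3. Spectral curves.

**(3.1) Good polynomials.** Call $Q\in\mathcal A$ *good* if the divisors
$$A,\qquad R_X=\operatorname{div}Q(2)+D,\qquad \operatorname{div}(\operatorname{disc}Q)+(2n-2)D$$
are reduced, pairwise disjoint and disjoint from $D$. Since $\deg L\ge2g+1$, Bertini's theorem shows that good polynomials form a dense open subset of $\mathcal A$.

Fix a good $Q\in\mathcal A(k)$. The curve $Y\subset X\times\mathbf P^1$ defined by $Q$ is smooth and ample, hence geometrically connected. Let $\pi:\Sigma\to Y$ be the smooth double cover given by $y+y^{-1}=z$. Its ramification divisor $R$ maps isomorphically to $R_X$ and has degree $d$. The polar divisor $\Pi$ of $y$ maps isomorphically to $D$, and $\operatorname{div}(1-y)=R-\Pi$.

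Let $\mathfrak j$ be the $\sigma$-anti-invariant part of the direct image of $\mathcal O_\Sigma$ on $X$. The Hurwitz formula gives
$$\dim H^1(\mathfrak j)=g_Y-1+d/2,\qquad g_Y-1=n(g-1)+(n-1)d,\qquad \deg\mathfrak j=-\ell d/2.\tag{3.1.1}$$

We need two groups with Lie algebra $H^1(\mathfrak j)$. The first is $\mathcal P=\ker(\operatorname{Nm}:\operatorname{Pic}\Sigma\to\operatorname{Pic}Y)$. The second is the group $\mathcal T$ of isomorphism classes of triples $(N,\zeta,e)$. Here $N$ is a line bundle on $\Sigma$, $\zeta:\operatorname{Nm}N\simeq\mathcal O_Y$, and $e$ is a section of $N|_R$ with $\zeta(e^2)=1$.

**(3.1.2) Proposition.** *There is an exact sequence*
$$0\to\operatorname{Pic}Y\to\operatorname{Pic}\Sigma\xrightarrow{1-\sigma}\mathcal T\xrightarrow{\ b\ }\ker(\operatorname{Br}Y\to\operatorname{Br}\Sigma)\to0 .$$
*For any Haar measure on $H^1(\mathfrak j)$ we have $\operatorname{vol}\mathcal T=2|2|^{d/2-1}\operatorname{vol}\mathcal P$.*

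*Proof:* A rational section of $N$ turns $\zeta$ into a function on $Y$, defined up to norms. Let $b$ be the class of the quaternion algebra $(k(\Sigma)/k(Y),\zeta)$. For an arbitrary function $\zeta$, the residues of this algebra away from $\pi(R)$ vanish exactly when $\operatorname{div}\zeta$ is a norm. Its residues on $\pi(R)$ then vanish exactly when $e$ exists. So $b$ is well defined and onto.

If $b=0$, we may take $\zeta=1$, and then the divisor of $N$ has the form $\mathfrak n-\sigma\mathfrak n$. Adding points of $R$ to $\mathfrak n$ adjusts the signs of $e$. This gives exactness at $\mathcal T$. The kernel of $1-\sigma$ consists of the bundles with a $\sigma$-linearization trivial on $R$, and these descend to $Y$. Finally $\pi^*$ is injective, because $R\ne\emptyset$.

Put $\mathcal J=\operatorname{Pic}\Sigma/\operatorname{Pic}Y$. The map $\mathcal J\to\mathcal T$ has derivative $2$. By Lichtenbaum duality its cokernel has the same order as $\operatorname{Pic}Y/\operatorname{Nm}\operatorname{Pic}\Sigma$. The map $\mathcal P\to\mathcal J$ has derivative $1$, kernel $(\operatorname{Pic}Y)[2]$ and cokernel $\operatorname{Nm}\operatorname{Pic}\Sigma/2\operatorname{Pic}Y$. Therefore
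$$\operatorname{vol}\mathcal T=|2|^{\dim H^1(\mathfrak j)}\,\frac{\#(\operatorname{Pic}Y/2)}{\#(\operatorname{Pic}Y)[2]}\operatorname{vol}\mathcal P .$$
Now use (1.1.1) and (3.1.1). $\square$

**(3.2) The linear fibers.**

**(3.2.1) Proposition.** *Linear fixed points with polynomial $Q$ exist if and only if $M|_Y\in\operatorname{Nm}\operatorname{Pic}\Sigma$. In that case they form a $\mathcal P$-torsor, and $j=\mathfrak j$ at each of them.*

*Proof:* We first check that $E$ is an $\mathcal O_\Sigma$-module, with $y$ acting by $\gamma$. There are three kinds of points.

* Off $A\cup D$, the operator $\gamma$ is integral and $y$ generates $\mathcal O_\Sigma$.
* At a point of $A$, the alternating form $B-B^t$ has corank at least 2. So $\gamma+1$ is divisible by $t$ on the rank 2 block where $\gamma$ is congruent to $-1$. The element $(y+1)/t$ generates the corresponding factor of $\mathcal O_\Sigma$.
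* At a point of $D$, the form $B+B^t$ is nondegenerate. So $(1-\gamma)^{-1}=(B+B^t)^{-1}B$ is integral, and it has distinct eigenvalues modulo $t$.

Thus $E$ is the direct image of a line bundle $N=\mathcal O_\Sigma(-\mathfrak n)$, and $j=\mathfrak j$.

Write $M=\mathcal O(\mathfrak m)$. Then $B(a,a')=\operatorname{Tr}(\xi\, a\,\sigma a')$ with $\sigma\xi=-y\xi$. Equivalently, $\xi=\zeta/(1-y)$ with $\zeta\in k(Y)^*$. The divisor of the map $B$ of line bundles on $\Sigma$ is
$$\mathfrak e=\mathfrak n+\sigma\mathfrak n+\operatorname{div}\xi+\operatorname{Diff}_{\Sigma/X}-\mathfrak m|_\Sigma .$$
We need $\mathfrak e\ge0$ of degree $d$. Since $\sigma\mathfrak e=\mathfrak e+\operatorname{div}y$ is then effective too, this forces $\mathfrak e=\Pi$. Conversely, $\mathfrak e=\Pi$ gives the cokernel $\mathcal O_D$. Using $\operatorname{Diff}_{\Sigma/X}=R+\pi^*\operatorname{Diff}_{Y/X}$, the condition becomes
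$$\pi_*\mathfrak n+\operatorname{div}\zeta+\operatorname{Diff}_{Y/X}=\mathfrak m|_Y .\tag{3.2.2}$$

For $\zeta_0=1/(Q(-2)Q'(z))$ we have
$$-\operatorname{div}\zeta_0-\operatorname{Diff}_{Y/X}=2(A-D)|_Y-(n-2)\pi_*\Pi,$$
which is a norm. So (3.2.2) is solvable exactly when $M|_Y$ is a norm. Its solutions, with $\zeta$ taken up to a scalar, form a $\mathcal P$-torsor. $\square$

**(3.3) The orthogonal fibers.** We use the bilinear form attached by Wall [Wa] to an isometry. The gluing below is the multiplicative version of the one in [Hi].

**(3.3.1) Proposition.** *Orthogonal fixed points with polynomial $Q$ form a $\mathcal T$-torsor, and $j=\mathfrak j$ at each of them. The torsor has a point $W_0$ such that $\alpha(u\cdot W_0)=\operatorname{cores}_{Y/X}b(u)$ for all $u\in\mathcal T$.*

*Proof:* Given $(W,\gamma)$, put $E=W\cap(1-\gamma)W_K$ and $B(a,a')=((1-\gamma)^{-1}a,a')$. Then $B+B^t$ is the symmetric form on $E$, and $-B^{-1}B^t=\gamma$. The determinant of $B+B^t$ is $P(1)P(-1)$ modulo squares. Hence
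$$W_K=E_K\oplus Kw,\qquad \gamma w=w,\qquad (w,w)=-2/(Q(2)Q(-2)).\tag{3.3.2}$$

We claim that $(E,B)$ is a linear fixed point with $M=\mathcal O$. Off $R_X\cup D$ this is clear, and there $W$ is the orthogonal sum of $E$ and a line bundle.

At $x\in D$, the operators $t^{m_x}\gamma^{\pm1}$ are integral with exactly one unit eigenvalue. So the two corresponding eigenlines split off $W$. Since $t^{m_x}\Lambda^2\gamma$ is integral, $\gamma$ is integral on their complement, where it has distinct eigenvalues modulo $t$. So $W$ is a sum of eigenlines over $\bar k[[t]]$, and $B$ has cokernel $\mathcal O/t^{m_x}$.

At $x\in R_X$, let $w_x$ generate $W\cap Kw$, and let $E^\sharp$ be the dual lattice of $E$. The modules $W/(E\oplus\mathcal Ow_x)$, $E^\sharp/E$ and $\mathcal O/(w_x,w_x)$ are isomorphic. They are killed by $1-\gamma$ and $P(\gamma)$, hence by the uniformizer $P(1)$. By (3.3.2) their length is odd, so it is 1. Therefore $E^\sharp=(1-\gamma)^{-1}E$, and $B$ is perfect at $x$. This proves the claim.

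Conversely, $(E,B)$ determines $W_K$ by (3.3.2), and determines $W$ off $R_X$. Here $B$ is not taken up to a scalar. At $x\in R_X$, the lattice $W$ amounts to an anti-isometry between the one-dimensional discriminant forms of $E$ and $\mathcal Ow_x$. Every such choice gives a $\gamma$-stable lattice.

These gluing data are sections of $N(R)|_R$ with prescribed square. Changing the sign of $w$ has the same effect as the automorphism $-1$ of $N$. So the fixed points form a $\mathcal T$-torsor if there are any. Sections of $\mathfrak j$ vanish on $R$, so they preserve the gluing, and $j=\mathfrak j$.

For existence take $\zeta=\zeta_0$. Let $a(y)$ be a polynomial of degree less than $n$ over $K$. Then $a(y)a(y^{-1})=h(z)$ with $\deg h<n$. The residue theorem gives
$$\sum_{Q(z_i)=0}\frac{h(z_i)}{(z_i-2)Q'(z_i)}+\frac{h(2)}{Q(2)}=0 .$$
This says that $a(y)/(1-y)+a(1)w$ is isotropic. So $W_K$ has an isotropic subspace of dimension $n$, and is the split form. Its second residue at $x\in R_X$ vanishes, so the required anti-isometries exist. We obtain $W_0$ with $\alpha(W_0)=0$.

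Finally, multiplying $\zeta_0$ by $\zeta$ changes the Hasse invariant of the form $\operatorname{Tr}(\zeta_0\,a\,\sigma a')$ by $\operatorname{cores}(k(\Sigma)/k(Y),\zeta)$, and preserves its determinant [BCM, Theorem 4.3]. $\square$

**(3.4) Good fixed points.** Call a fixed point *good* if its polynomial is good. By (2.4.1), (3.1.1) and the equality $j=\mathfrak j$, good fixed points are regular.

**(3.4.1) Proposition.** *The set of good fixed points and the set $\mathfrak F^\circ$ differ by a null set.*

*Proof:* Both are Zariski open in the smooth part of the moduli space of fixed points. So it suffices to show, over $\bar k$, that their intersection is dense in each. By (2.4.3) and (2.4.2), the map $\mathfrak F^\circ\to\mathcal A$ is generically submersive. Hence good points are dense in $\mathfrak F^\circ$.

Conversely, fix a component of $\mathcal A$, that is, a square root $L$ of $\mathcal O(D)$. Over $\bar k$ the group $\mathcal P$ is connected, since $\pi$ is ramified. The group $\mathcal T=\operatorname{Pic}\Sigma/\operatorname{Pic}Y$ has two components. So the good points over $L$ form one component in the linear case and at most two in the orthogonal case. It is enough to find a point of $\mathfrak F^\circ$ for every $L$ and, in the orthogonal case, for each Stiefel–Whitney class.

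In the linear case fix $\det E=M^n\otimes L^{-1}$ and $\det E_1=(\det E)(D_1)$. Moduli spaces with fixed determinant are irreducible. By (2.1), a generic pair $(E,E_1)$ is joined by a free modification of type $D_1$. Likewise $(E_1,E^*\otimes M)$ is joined by a free modification of type $D_2$. Moving the first into general position, we get the required point.

In the orthogonal case use bundles $\mathcal W$ for the even Clifford group $GSpin_{2n+1}$ with a fixed norm line bundle $\nu$. Their moduli stack is irreducible, and the parity of $\deg\nu$ is the Stiefel–Whitney class. A modification of type $D$ changes $\nu$ to $\nu(D)$, which is the norm of $\mathcal W\otimes L$. The same argument joins $\mathcal W$ to $\mathcal W\otimes L$. The spinor trace of the resulting fixed point is a section of $L$, as required. $\square$

## §4. Comparison of traces and the proof of the main theorem.

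**(4.1) The comparison.** Theorem 1.3.1(a) in the linear case is proved in the Appendix, which uses only §1 and (2.1).

**(4.1.1) Theorem.** *Let $\deg D_1,\deg D_2\ge d_0$. The identity*
$$\iint\chi_M(W)\,\mathcal K_1(W,W_1)\mathcal K_2(W_1,W)=\iint \mathcal K_1(E,E_1)\mathcal K_2(E_1,E^*\otimes M)$$
*holds in $[0,\infty]$ for $M=\mathcal O$. If this value is finite, it holds for all $M\in\operatorname{Pic}X$.*

*Proof:* For odd $d$ both sides vanish. For even $d$ apply (2.2.1) and (3.4.1), and integrate first along the fibers over good $Q$.

By (2.4.2) and (2.3.3), $\mu^{SO}$ is the product of a density $dQ$ on $\mathcal A(k)$ and a Haar measure on $H^1(\mathfrak j)$ depending only on $Q$. By (2.3.4), $\langle\tau^{GL}\rangle=2^{2g-2}\langle\tau^{SO}\rangle$. So $\mu^{GL}$ is the same product multiplied by $|2|^{g-1}$.

By (3.2.1), the fiber over $Q$ contributes to the right side
$$2|2|^{-g}\cdot|2|^{g-1}\operatorname{vol}\mathcal P=2|2|^{-1}\operatorname{vol}\mathcal P$$
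if $M|_Y$ is a norm, and zero otherwise.

By (3.3.1), $\chi_M(u\cdot W_0)=\langle b(u),M|_Y\rangle$ is a character of $\mathcal T$. By (3.1.2) and Lichtenbaum duality, it is trivial exactly when $M|_Y$ is a norm. In that case the fiber contributes to the left side
$$|2|^{-d/2}\operatorname{vol}\mathcal T=2|2|^{-1}\operatorname{vol}\mathcal P,$$
and otherwise it contributes zero. $\square$

**(4.2) Proof of Theorem 1.3.1(a) in the orthogonal case.** Take $D_1=D_2=mx$, with $m$ a large power of 2. On the linear side $H_x^m$ is Hilbert–Schmidt, so the right side of (4.1.1) is finite. On the orthogonal side $\mathcal K_1$ is symmetric. So (4.1.1) gives $\iint \mathcal K_1^2<\infty$, and $H_x^m$ is Hilbert–Schmidt there too.

For $f\ge0$, symmetry and the Cauchy–Schwarz inequality give $\|H_x^if\|^2\le\|f\|\,\|H_x^{2i}f\|$. Iterating, we get $\|H_x\|\le\|H_x^m\|^{1/m}$. Thus $H_x$ is a bounded self-adjoint operator with a Hilbert–Schmidt power, so it is compact. Commutativity is (1.2.3). $\square$

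**(4.3) Proof of Theorem 1.3.1(b).** Fix $x$ and $m$ as above. Let $D_1=mx$ and $D_2=mx+D'$, with $D'\ge0$ arbitrary. Both operators $H_{D_i}$ are Hilbert–Schmidt, so (4.1.1) reads
$$\operatorname{Tr}(\chi_MH_D\mid\mathcal H^{SO})=\operatorname{Tr}(H_D\theta_M\mid\mathcal H^{GL}).$$
On the $\omega$-components, $\chi_M=\omega(M)$ and $\theta_M=\omega(M)\theta$. Fourier inversion on $\operatorname{Pic}X/2$ gives
$$\operatorname{Tr}(H_D\mid\mathcal H^{SO}_\omega)=\operatorname{Tr}(H_D\theta\mid\mathcal H^{GL}_\omega).$$

Eigenspaces with non-real $\beta$ are permuted by $\theta$ and contribute nothing. For real $\beta\ne0$, let $a(\beta)$ be the difference of the two sides of (1.3.1)(b). For every $D'=\sum m'_{x'}x'$ we obtain the absolutely convergent identity
$$\sum_\beta a(\beta)\,\beta(x)^{2m}\prod_{x'}\beta(x')^{m'_{x'}}=0 .$$
So the finite signed measure $\sum a(\beta)\beta(x)^{2m}\delta_\beta$ on the compact space $\prod_{x'}[-\|H_{x'}\|,\|H_{x'}\|]$ annihilates all polynomials. Here $\|H_{x'}\|$ is the larger of the two norms. By the Stone–Weierstrass theorem the measure is zero. Hence $a(\beta)=0$ whenever $\beta(x)\neq0$. Since $x$ was arbitrary, the theorem follows. $\square$

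## Appendix. Estimates in the linear case.

We prove Theorem 1.3.1(a) for $GL_{2n}$. The plan is to lift the Hecke operators to a compact manifold.

**(A.1) Charts.** Let $\mathbf S$ be a smooth $k$-variety with a family of bundles $E_s$ of locally constant determinant. Assume that its Kodaira–Spencer map to $H^1(V)$ is everywhere onto. A *chart* is a compact open subset $S\subset\mathbf S(k)$. The bundles need not be stable, but almost all of them lie in $\mathfrak B$.

Choose a positive locally constant section $\sigma_S$ of $|\Omega^{\rm top}_{\mathbf S}|\otimes|\operatorname{Det}V|^{-1/2}$. For a function $h\geq0$ on $S$, define a half-density $I_S(h)$ on $\mathfrak B$ by
$$\int_{\mathfrak B}I_S(h)f=\int_Sh(s)\,\sigma_S\,f(E_s).$$
The spaces $L^r$ of a compact manifold refer to a smooth positive measure. Call an operator between such spaces *admissible* if it is positive and bounded on $L^r$ for all sufficiently large $r\le\infty$.

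The next lemma is a variant of estimates in [GHS] and [Po].

**(A.1.1) Lemma.** *Let $a:J\to S$ and $b:J\to S'$ be analytic maps of compact manifolds. Assume that $a$ is submersive, and that the restriction of $b$ to each fiber of $a$ is submersive on a dense subset. Then there are $C,\varepsilon>0$ such that, for small $\delta\in q^{\mathbf Z}$, we have $b_*a^*=U_\delta+U'_\delta$ with both terms positive, where:*

* *$U_\delta$ takes values in functions constant on balls of radius $\delta^2$;*
* *$\|U'_\delta\|_{L^1\to L^1}\le C\delta^\varepsilon$.*

*Proof:* Locally $a$ is a projection $(s,u)\mapsto s$ of polydiscs, and $b$ is given by power series with integral coefficients. Some maximal minor $m$ of $\partial b/\partial u$ is not identically zero on the central fiber. After shrinking, Weierstrass preparation gives $\operatorname{vol}\{u:|m(s,u)|\le\delta\}\le C\delta^\varepsilon$, uniformly in $s$. Let $U_\delta'$ be the contribution of this set.

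Its complement in each fiber is a union of balls of radius $\delta$. By Hensel's lemma, $b$ sends the Haar measure of such a ball to a measure invariant under translations of size $\delta^2$. $\square$

Taking $S$ to be a point and optimizing in $\delta$, we get, for some $\varepsilon'>0$ and all measurable $\mathsf A\subset S'$,
$$\operatorname{vol}(b^{-1}\mathsf A)\le C\operatorname{vol}(\mathsf A)^{\varepsilon'}.\tag{A.1.2}$$

**(A.2) Square integrability.** For $h=1$ the next statement is the $L^2$-property conjectured in [BK2] and studied in [KP]. The Rees construction in its proof is the one used in [AHH].

**(A.2.1) Proposition.** *The map $I_S:L^r(S)\to\mathcal H^{GL}$ is bounded for large $r$.*

*Proof:* The number $\|I_S(h)\|^2$ is the integral of $h(s_1)h(s_2)$ over $S\times_{\mathfrak B}S$. Up to finitely many twists of the second family, this set lies in the smooth variety $\mathbf I$ of pairs with $E_{s_1}\simeq E_{s_2}$ stable. Up to a bounded factor the density is $|\Phi|^{1/2}$, where $\Phi$ is the 2-canonical form on $\mathbf I$ given by local generators of $(\Omega^{\rm top}_{\mathbf S})^2\otimes(\operatorname{Det}V)^{-1}$.

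Choose a smooth $\bar{\mathbf I}\supset\mathbf I$, proper over $\mathbf S\times\mathbf S$, with normal crossing boundary. We will show that $\operatorname{ord}\Phi>-2$ along every boundary divisor. Then $|\Phi|^{1/2}$ lies locally in $L^{3/2}$. By (A.1.2) and Hölder's inequality, its direct image on $S$ has a density in some $L^{1+\varepsilon}$. The inequality $2h(s_1)h(s_2)\le h(s_1)^2+h(s_2)^2$ then gives the proposition.

Let $O$ be the local ring of a boundary divisor, with uniformizer $\pi$. The two projections give vector bundles $\mathcal E_1,\mathcal E_2$ on $X_O$, whose generic fibers we identify. Let $A_1,A_2$ be the pullbacks of the tangent bundle of $\mathbf S$. They map onto $T_i=H^1(\operatorname{End}_0\mathcal E_i)$. For a generically bijective map of finitely generated $O$-modules, write $\operatorname{ind}$ for the length of the cokernel minus that of the kernel.

Suppose we have a module $T_0$ with compatible generically bijective maps to $T_1$ and $T_2$. Suppose also that $\Lambda\subset\operatorname{Der}_k O$ is a lattice such that the two Kodaira–Spencer classes of each $\partial\in\Lambda$ come from one element of $T_0$. Then $\Lambda$ injects into
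$$\mathsf P=\ker(A_1\oplus T_0\oplus A_2\twoheadrightarrow T_1\oplus T_2),$$
which is generically the tangent space of $\mathbf I$. Taking determinants gives
$$\operatorname{ord}\Phi(\det\Lambda)=2\operatorname{ind}(\Lambda\to\mathsf P)+\sum_{i=1,2}\operatorname{ind}(T_0\to T_i)\ \ge\ \sum_{i=1,2}\operatorname{ind}(T_0\to T_i).\tag{A.2.2}$$

If $\mathcal E_1=\pi^j\mathcal E_2$ for some $j$, take $T_0=T_1=T_2$ and $\Lambda=\operatorname{Der}_k O$. This gives $\operatorname{ord}\Phi\ge0$.

Otherwise let $\Lambda$ consist of the derivations preserving $(\pi)$. The left side of (A.2.2) is then $\operatorname{ord}\Phi+2$. Put
$$\mathcal R=O[s,t]/(st-\pi),\qquad\mathcal F=\bigoplus_{i\in\mathbf Z}\ \mathcal E_1\cap\pi^i\mathcal E_2 .$$
Here $t$ has degree $-1$ and acts by inclusion, while $s$ has degree $1$ and acts by $\pi$. Since $\mathcal F_{i+1}\cap\pi\mathcal F_{i-1}=\pi\mathcal F_i$, the sequence $s,t$ is regular on $\mathcal F$. So $\mathcal F$ is a graded coherent sheaf on $X_{\mathcal R}$, flat over $\mathcal R$. It is the pullback of $\mathcal E_1$ where $t\ne0$, and of $\mathcal E_2$ where $s\ne0$.

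Let $T_0$ be the traceless part of degree zero in $\operatorname{Ext}^1(\mathcal F,\mathcal F)$. The corresponding parts of $\operatorname{Hom}$ and of the higher $\operatorname{Ext}$ vanish. A derivation with $\partial\pi=u\pi$ extends to $\mathcal R$ by $\partial s=0$, $\partial t=ut$. The Kodaira–Spencer class of $\mathcal F$ along it is the required element of $T_0$.

Represent $R\operatorname{Hom}(\mathcal F,\mathcal F)$ by a finite complex of graded free $\mathcal R$-modules. For a generator of degree $w$, the two localizations of the degree zero part have colengths adding up to $|w|$. Let $\bigoplus F_i$ be the fiber of $\mathcal F$ at $s=t=0$, and put $r_i=\operatorname{rk}F_i$. Riemann–Roch gives
$$\sum_{i=1,2}\operatorname{ind}(T_0\to T_i)=-\sum_{i,j}|i-j|\,\chi(F_i,F_j)=(g-1)\sum_{i,j}|i-j|\,r_ir_j .$$
The $r_i$ are the multiplicities of the elementary divisors of $\mathcal E_1,\mathcal E_2$ at the generic point of the special fiber. At least two of them are nonzero, since $\mathcal E_1\ne\pi^j\mathcal E_2$ for all $j$. So the sum is positive. $\square$

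**(A.3) Reduction to one chart.** The following is a quantitative form of the boundedness property in [BK2], [BKP].

**(A.3.1) Proposition.** *There is a chart $S_0$, with $I_{S_0}(1)>0$ almost everywhere, such that for every chart $S$ we have $I_S=I_{S_0}\circ\mathsf R$ with $\mathsf R$ admissible.*

*Proof:* Write $S\prec S'$ if $I_S=I_{S'}\circ \mathsf R$ with $\mathsf R$ admissible. This relation is transitive and local on $S$.

It holds if every bundle in $S$ occurs in $S'$, up to a square twist. Indeed, the variety of triples ($s$, $s'$, an isomorphism up to scalars) is smooth over both $\mathbf S$ and $\mathbf S'$. Choose in it a compact open set $J$ mapping onto $S$ and into $S'$. Pullback to $J$ followed by direct image, with a suitable locally constant weight, is the required $\mathsf R$. The same smoothness shows that occurring in $S'$ is an open condition in any family with fixed determinant.

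Consider the bundles whose consecutive Harder–Narasimhan slopes differ by at most $2g-2$. Up to square twists they form a bounded family. So they are subsheaves, with finitely many determinants, of one bundle of rank $2n$. The corresponding Quot schemes have compact sets of $k$-points. Hence all these bundles occur in one chart $S_0$.

It now suffices to show that every bundle $E$ occurs in some chart $S\prec S_0$. We use induction on the Harder–Narasimhan polygon. If $E$ does not occur in $S_0$, it has a gap larger than $2g-2$. Then $E=E_1\oplus E_2$, where $E_1$ has the higher slopes and $\operatorname{Ext}^1(E_2,E_1)=\operatorname{Hom}(E_1,E_2)=0$.

Let $(E_1,E_2)$ vary in a small versal family with fixed product of determinants. The extensions $0\to E_2\to E_u\to E_1\to0$ with $\|u\|\le1$ form a chart $S$ containing $E$. For $u\ne0$ the polygon of $E_u$ is strictly below that of $E$: a subbundle with the rank and degree of $E_1$ would split the extension. So the sphere $S'=\{\|u\|=1\}$ satisfies $S'\prec S_0$ by induction. It remains to prove $S\prec S'$.

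Put $\chi_{ij}=\chi(E_i,E_j)$ and $r_i=\operatorname{rk}E_i$. The filtration trivializes $\operatorname{Det}V$ along the $u$-direction. The isomorphism $E_u\simeq E_{cu}$ acts on this line by $c^{\chi_{12}-\chi_{21}}$. The substitution $u\mapsto cu$ multiplies $|du|$ by $|c|^{-\chi_{12}}$. So the integrand defining $I_S$ is multiplied by
$$|c|^{-(\chi_{12}+\chi_{21})/2}=|c|^{r_1r_2(g-1)}.$$
We can therefore take
$$(\mathsf Rh)(u)=\sum_{i\ge0}q^{-ir_1r_2(g-1)}h(\varpi^iu).$$
The $L^r(S')$-norm of $h(\varpi^i\,\cdot)$ is at most $q^{i|\chi_{12}|/r}\|h\|_r$. So $\mathsf R$ is admissible. $\square$

**(A.4) End of the proof.** Write $I=I_{S_0}$, and let $H$ be $H_x$ or $H_x^*$. The chains of $m$ minuscule modifications at $x$ starting from $S_0$ form a compact manifold $S_m$. It is submersive over $S_0$, and the last bundle makes it a chart. By (1.2.1), $H^mI$ is pullback to $S_m$ followed by $I_{S_m}$.

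Take $m=1$. By (A.3.1), $HI=IT_H$ with $T_H$ admissible. So $w=I(1)$, which is positive and finite almost everywhere, satisfies $H_xw\le Cw$ and $H_x^*w\le Cw$. By Schur's test $H_x$ is bounded. By (1.2.3) the $H_x$ are normal and commute.

Now take $m$ large. As in [EFK2] and [Po], we use the fact that long chains dominate the moduli space. By (2.1.1), for *every* $s\in S_0$ the generic chain starting at $E_s$ has $H^1(V_+)=0$. So its last bundle moves versally while $s$ stays fixed.

Let $J$ be the correspondence from $S_m$ to itself constructed at the start of the proof of (A.3.1). Its two maps, to $S_0$ through the first projection and to $S_m$ by the second, satisfy the hypotheses of (A.1.1). The second map is also submersive, so $U'_\delta$ is bounded on $L^\infty$ uniformly in $\delta$. By interpolation its norm on $L^r$ is at most $C\delta^{\varepsilon/r}$.

Fix a large finite $r$ and put $\mathsf H=(H_x^*)^mH_x^m$. Composing with admissible operators, we obtain $T$ on $L^r(S_0)$ with $\mathsf HI=IT$ and the following property. For every small $\rho>0$,
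$$T=T_\rho+T'_\rho,\qquad \operatorname{rk}T_\rho\le C\rho^{-c},\qquad\|T'_\rho\|\le\rho/4 .$$

The function $\det\bigl(1-zT_\rho(1-zT'_\rho)^{-1}\bigr)$ is holomorphic for $|z|\le2/\rho$ and equals 1 at $z=0$. It is bounded there by $(C/\rho)^{\operatorname{rk}T_\rho}$, and its zeros are the inverses of the eigenvalues of $T$. By Jensen's formula, the number $N(\rho)$ of eigenvalues of $T$ of modulus greater than $\rho$ is at most $C\rho^{-c-1}$.

We pass to $\mathsf H$ by an argument of Lax [Lax]. There is a $T$-invariant closed subspace of codimension $N(\rho)$ on which $T$ has spectral radius at most $\rho$. For $h$ in this subspace, (A.2.1) gives $\limsup_i\|\mathsf H^iIh\|^{1/i}\le\rho$. So $Ih$ is killed by the spectral projector of $\mathsf H$ for $(\rho,\infty)$.

The range of $I$ is dense, since it contains $uw$ for every bounded measurable function $u$ on $\mathfrak B$. Hence this projector has rank at most $N(\rho)$. So the eigenvalues of $\mathsf H=(H_x^*H_x)^m$ decay polynomially. Therefore $H_x$ is compact and has a power of trace class. $\square$
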